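\documentclass[a4paper,11pt]{amsart}
\usepackage[textwidth=15cm,textheight=21cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\kb}{\overline{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{teo}{Theorem}[section]
\newtheorem*{teo2}{Theorem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}
\newtheorem{osse}[teo]{Remark}
\numberwithin{equation}{section}

\title[The Grothendieck conjecture at the characteristic]{Stickelberger series and the
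Grothendieck conjecture at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a global function field of characteristic $p$ and let $\m$ be a nonzero modulus all of
whose multiplicities are at least $2$. We prove that $F$ is determined by its geometrically pro-$p$
Galois group with ramification bounded by $\m$: every Frobenius-preserving isomorphism between
two such groups comes from a unique isomorphism of fields. We exclude only the case in which $F$ has
$p$-rank zero and $\m$ is supported on one rational place, where the statement is false. For
large $\m$, supported on at least two geometric points, the $p$-adic Iwasawa module of the ray
class tower already determines $F$. By the Main Conjecture these objects know a Stickelberger series up to a
unit, and our main step is to recover the unit for almost all characters.
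\end{abstract}

\maketitle

\section{Introduction}

Class groups, Galois groups and $L$-functions are the basic invariants of a global field. One
wants to know how they are related, and how much of the field they remember. For the $p$-part of the
class groups of a function field $F$ of characteristic $p$, the first question is answered by the
Iwasawa Main Conjecture. After the work in \cite{Crew}, \cite{Bur}, \cite{GP} and
\cite{ABBL}, Bandini and Coscelli \cite{BC} studied the tower generated by the
$\mathfrak{p}$-power torsion of a Hayes module. They proved that a Stickelberger series generates
the Fitting ideals of most components of its Tate modules and class groups. An equivariant version is due to
Bley and Popescu \cite{BP}. This paper is about the second question.

\noindent That question is the subject of Grothendieck's anabelian conjecture. Over finite fields
it was settled by Uchida \cite{Uc} for absolute Galois groups, by Tamagawa \cite{Ta} for affine
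curves and by Mochizuki \cite{Mo} for projective curves. Sa\"{\i}di and Tamagawa \cite{ST1, ST2}
showed that a large set of primes different from $p$ is enough, and metabelian quotients are treated
in \cite{Met}. In a parallel development, Cornelissen \cite{Cor}, Booher and Voloch
\cite{BV1, BV2} and Castle, Dan-Cohen and Hasson \cite{CDH} recovered curves from abelian
$L$-functions; the last three papers build on \cite{BKT} and on a theorem of Zilber \cite{Zi}.

\noindent All these results use primes $\ell\neq p$, through $\ell$-adic cohomology, Kummer theory
or characters of order $\ell$. The information at $p$ looks much too poor. Maximal pro-$p$ Galois
groups are free, there are no roots of unity of order $p$, and $p$-adic \'etale cohomology counts
points only modulo $p$. Likewise, a Fitting ideal determines the Stickelberger series only up
to a unit, so it sees only the part of slope zero. The closest positive result we know at $p$ is
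local: by a theorem of Abrashkin \cite{Ab}, a local field is determined by its pro-$p$ Galois group
together with the whole ramification filtration.

\subsection{Our results}
We show that the information at $p$ does determine $F$, as soon as ramification is bounded. Let $k$
be the constant field of $F$, let $S$ be a nonempty finite set of places and let
$\m=\sum_{\nu\in S}(n_\nu+1)\nu$ with all $n_\nu\geqslant 1$. Denote by $F_\m$ the maximal pro-$p$
extension of $F\kb$ which is unramified outside $S$ and whose upper ramification groups $G^u$ at the
places above $\nu\in S$ are trivial for $u>n_\nu$. For abelian extensions this says that the
conductor divides $\m$. We put
\[ \Pi_\m:=\Gal(F_\m/F)\,,\qquad \rho:=s+\deg S-1\,, \]
where $s$ is the $p$-rank of $F$. Thus $\rho>0$ unless $s=0$ and $S$ is a single rational place.
Let $(F',\m')$ be a second pair with the same constant field. An isomorphism of Galois groups is a
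\emph{$G_k$-isomorphism} if it commutes with the projections to $G_k=\Gal(\kb/k)$.

\subsubsection{Analytic side}
Up to finite index, the characters of order $p$ and bounded conductor are parametrized by an affine
space. For such a character $\chi$ the Stickelberger series specializes to a polynomial
$\Theta(X,\chi)$. Its degree grows with the conductor, but it has only $\rho$ reciprocal roots which
are $p$-adic units. Under a hypothesis which holds after a finite extension inside $F_\m$, we prove
in Section \ref{SecUnit} that for almost all $\chi$ \emph{every} reciprocal root is conjugate to one
of these (Theorem \ref{ThmVisible}). No ordinarity assumption is needed. In Section \ref{SecCurves}
we deduce that the unit roots determine a curve inside an abstract additive group, and then the
function field of that curve.

\subsubsection{Algebraic side}
Our main result is the following form of the Grothendieck conjecture. Neither inertia groups nor
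ramification filtrations are part of the data.

\begin{teo2}{\rm (Theorem \ref{ThmMain})}
Assume $\rho>0$. For every $G_k$-isomorphism $\varphi:\Pi_\m\to\Pi'_{\m'}$ there is a unique
isomorphism of fields $\iota:F_\m\to F'_{\m'}$ with $\varphi(\delta)=\iota\delta\iota^{-1}$ for
all $\delta\in\Pi_\m$. It maps $F$ onto $F'$ and $S$ onto $S'$.
\end{teo2}

\noindent Let $\cF$ be the maximal abelian extension of $F\kb$ in $F_\m$. It is generated by the
$p$-parts of the ray class fields modulo $\m$ of all constant extensions of $F$. Let $T_p(\cF)$ be
the inverse limit of the $p$-adic Tate modules of the Jacobians of its finite subextensions.

\begin{teo2}{\rm (Theorem \ref{ThmIwasawa})}
Assume that $\deg S\geqslant 2$ and that some $n_\nu$ exceeds twice the genus of $F$, and assume the
same for $(F',\m')$. If there is a $G_k$-isomorphism $\Gal(\cF/F)\simeq\Gal(\cF'/F')$ under which
the Iwasawa modules $T_p(\cF)$ and $T_p(\cF')$ are isomorphic, then $F\simeq F'$.
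\end{teo2}

\begin{osse}
The first theorem fails if $\rho=0$, and it fails if the bound on ramification is dropped
(Proposition \ref{PropSharp}). As usual, $\iota$ need not be $k$-linear. We assume, and do not prove,
that $\varphi$ respects Frobenius, and we say nothing about $S=\emptyset$.
\end{osse}

\subsection{Setting and notations}
\begin{enumerate}
\item[$\bullet$] $\wp(x)=x^p-x$, and $[f]$ is the class of $f$ modulo $\wp$. We write $\kb\{\tau\}$
for the ring of additive polynomials, with $\tau c=c^p\tau$; its one-sided ideals are principal.
\item[$\bullet$] $F^{ar}=F\kb$ and $\overline{\Pi}=\Gal(F_\m/F^{ar})$. Homomorphisms of profinite
groups and modules are continuous.
\item[$\bullet$] A \emph{layer} is a finite extension $L$ of $F^{ar}$ in $F_\m$. Its curve over
$\kb$ is $C_L$, with Jacobian $J_L$ of $p$-rank $s_L$. The \emph{cusps} of $L$ are its places above
$S$; they form a set $S_L$, and $U_L=C_L-S_L$.
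\item[$\bullet$] $\rho_L=s_L+|S_L|-1$. By the Deuring--Shafarevich formula,
$\rho_L=[L:F^{ar}]\rho$.
\item[$\bullet$] $\cH_L=\Hom(\Gal(F_\m/L),\F_p)$, viewed inside $L/\wp L$ by Artin--Schreier theory.
\item[$\bullet$] $E=\Q(\mu_p)$ and $\psi:\F_p\to\mu_p$ is a fixed isomorphism. We fix embeddings of
$\overline{\Q}$ in $\mathbb{C}$ and in $\overline{\Q}_p$; \emph{unit} means $p$-adic unit.
\end{enumerate}

\section{Stickelberger series and Artin--Schreier characters}\label{SecAS}
In this section we put coordinates on $\cH_L$, show that they generate the function field of enough
layers, and attach polynomials to them.

\subsection{Admissible functions}
Let $L$ be a layer and $a$ a cusp above $\nu$. The Herbrand function of the local extension sends
$n_\nu$ to an integer $n_a\geqslant 1$. By the behaviour of the upper numbering under passage to open
subgroups \cite[Chapter IV]{Se}, $F_\m$ is also the maximal pro-$p$ extension of $L$ unramified
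outside $S_L$ with $G^u=1$ for $u>n_a$ at every cusp $a$.

\begin{defi}
A function $f\in F_\m$ is \emph{admissible} if $cf\in\wp F_\m$ for all $c\in\kb$. We write $\cW_L$
for the $\kb\{\tau\}$-module of admissible functions in $L$.
\end{defi}

\begin{lemma}\label{LemAdm}
Let $L$ be a layer.
\begin{enumerate}
\item[(a)] The module $\cW_L/\kb$ is free of finite rank $r\geqslant|S_L|$. If $g=(g_1,\dots,g_r)$
lifts a basis, then $\lambda\mapsto[\lambda\cdot g]$ identifies $\kb^r$ with the image $\cH_L^0$
of $\cW_L$ in $\cH_L$.
\item[(b)] Given at each cusp $a$ a local $\F_p$-valued character with break at most $n_a$, some
element of $\cH_L^0$ restricts to all of them. The index of $\cH_L^0$ in $\cH_L$ is finite.
\item[(c)] For each cusp $a$, with uniformizer $t$, there is $f_a\in\cW_L-L^p$ whose only pole is
$a$ and whose polar part has the form $\sum_i c_it^{-p^i}$.
\end{enumerate}
\end{lemma}

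\begin{proof}
Suppose that $f$ has polar part $\sum c_{ij}t^{-jp^i}$ at some place, with $p\nmid j$. Locally,
\begin{equation}\label{EqPolar}
[cf]=\Big[\sum_j\Big(\sum_i(cc_{ij})^{1/p^i}\Big)t^{-j}\Big]\,,
\end{equation}
and the break is the largest $j$ with nonzero coefficient. If the $c_{ij}$ are not all zero for a
given $j$, that coefficient is a surjective function of $c$ with finitely many zeros. So $f$ is
admissible if and only if it is regular on $U_L$ and only indices $j\leqslant n_a$ occur at each
cusp $a$. In particular $f\in L$ is admissible whenever $\wp(f)$ is.

\noindent The allowed polar parts form a free $\kb\{\tau\}$-module $P$ of rank
$r=\sum_a(n_a-\lfloor n_a/p\rfloor)$, and $\cW_L/\kb$ is the kernel of $P\to H^1(C_L,\mathcal{O})$.
It has finite codimension, so it is free of rank $r$. Since $\cH^0_L=\cW_L/\wp\cW_L$ and
$\kb\{\tau\}=\kb\oplus(\tau-1)\kb\{\tau\}$, we get (a).

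\noindent The operator $\wp$ is surjective on every $\kb\{\tau\}$-module of finite dimension over
$\kb$. Hence $\cW_L\to P/\wp P$ is onto, and $P/\wp P$ is the group of collections of local
characters in (b). The kernel of $\cH_L\to P/\wp P$ is the finite group $H^1(C_L,\F_p)$, and (b)
follows. Finally, the classes of the $t^{-p^i}$ in $H^1(C_L,\mathcal{O})$ are linearly dependent.
This gives a function with the polar part required in (c), and we extract $p$-th roots from it as
long as we can.
\end{proof}

\subsection{Good layers}
\begin{defi}
Let $K_L\subseteq L$ be the field generated over $\kb$ by the functions in $\cW_L$ which are regular
at one cusp at least. The layer $L$ is \emph{good} if $K_L=L$.
\end{defi}

\noindent The fields $K_L$ increase with $L$. A good layer has at least two cusps and satisfies
$L=\kb(g_1,\dots,g_r)$. If $\deg S\geqslant2$ and some $n_\nu$ exceeds twice the genus, then
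$F^{ar}$ is good, because $n_\nu a$ is very ample for a cusp $a$ above $\nu$.

\begin{lemma}\label{LemUnique}
Let $\theta$ be an automorphism of the field $L$ which fixes every element of a subgroup of finite
index of $\cH_L$. Then $\theta$ is the identity on $K_L$.
\end{lemma}

\begin{proof}
Let $a$ be a cusp. Apply \eqref{EqPolar} to $f_a$: for all $b$ in a subgroup $\Lambda$ of finite
index of $\kb$, there is a $\theta$-invariant class which is unramified away from $a$ and equals
$[b/t]$ at $a$. So $\theta$ fixes $a$, and $\theta(b)u=b$ for $b\in\Lambda$, where $u$ is the
value of $t/\theta(t)$ at $a$. Every element of $\kb^\times$ is a ratio of elements of $\Lambda$,
hence $\theta$ is $\kb$-linear.

\noindent For $f\in\cW_L$ we now have $[c(\theta f-f)]=0$ for infinitely many $c$. By \eqref{EqPolar}
the function $\theta f-f$ has no poles, so it is constant. If $f$ is regular at a cusp, evaluation
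there shows that the constant is $0$.
\end{proof}

\begin{prop}\label{PropUnion}
If $\rho>0$, the union $K_\infty$ of the fields $K_L$ is $F_\m$.
\end{prop}

\begin{proof}
There is a layer $L$ with $|S_L|\geqslant2$ and $s_L\geqslant1$. Indeed we can take an extension of
degree $p$, unramified if $s\geqslant 1$ and ramified at every cusp if $s=0$.

\noindent We first show that the kernel $N$ of the action of $\overline{\Pi}$ on $K_\infty$ is
trivial. It fixes the functions $f_a$ of all layers containing $L$, so it fixes every place of
$F_\m$ above $S$ and lies in all the corresponding inertia groups. Choose two such places
$w\neq w'$. If $N\neq1$, some open subgroup containing $N$ has an $\F_p$-valued character $\chi_0$
which is nonzero on $N$. After shrinking that subgroup, $w$ and $w'$ lie over distinct cusps of its
fixed field. By Lemma \ref{LemAdm}(b) there is a character which agrees with $\chi_0$ on the inertia
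at $w$ and is unramified at $w'$. It is both nonzero and zero on $N$, which is absurd.

\noindent Put $K=K_\infty\cap L$. Since $N=1$, we have $K_\infty L=F_\m$, and $K_\infty/K$ is Galois
with group $\Gal(F_\m/L)$. It remains to see that $K=L$. As $f_a\in K$, the extension $L/K$ is
separable and its degree $e$ is a power of $p$. Let $\pi:C_L\to C$ be the corresponding map of
curves and let $J$ be the Jacobian of $C$. Every unramified character $\Gal(F_\m/L)\to\Z_p$ is a
character of $\Gal(K_\infty/K)$. Its values on any inertia group of $K$ form a finite subgroup of
$\Z_p$, so it is unramified over $K$. Thus $\pi^*:H^1(C,\Z_p)\to H^1(C_L,\Z_p)$ is bijective, and so is
its dual $\pi_*:T_pJ_L\to T_pJ$.

\noindent Suppose $e>1$. From $\pi_*\pi^*=e$ we get $\pi^*T_pJ\subseteq pT_pJ_L$, so $\pi^*$ kills
the group $J[p](\kb)$, which is nonzero because $s_L\geqslant1$. But if $pD=\mathrm{div}(h)$ on $C$
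and $\pi^*D$ is principal, then $h\in L^p$. By separability $h\in K^p$, and $D$ is principal. This
contradiction gives $e=1$.
\end{proof}

\begin{lemma}\label{LemGood}
Let $L$ be a layer, Galois over $F$, with $K_L\supseteq F^{ar}$. Then $K_L$ is a good layer, Galois
over $F$, and $\Gal(F_\m/K_L)$ is the kernel of the action of $\overline{\Pi}$ on $\cH^0_L$.
\end{lemma}

\begin{proof}
The first assertions follow from the definitions, and the kernel fixes $K_L$ by Lemma
\ref{LemUnique}. Conversely, let $\delta$ fix $K_L$. Since $|S_L|\geqslant 2$, it fixes the
admissible functions with a single pole, which span a submodule of finite codimension in
$\cW_L/\kb$. So $(\delta-1)(\cW_L/\kb)$ is a submodule of finite dimension of a free module, and it
is zero.
\end{proof}

\subsection{Stickelberger series}\label{SecStick}
Fix a layer $L$ and a basis $g$ as in Lemma \ref{LemAdm}. A \emph{model} of $L$ is a finite extension
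$L_0$ of $F$ with $L_0\kb=L$, which contains the $g_i$ and has only rational places above $S$. Below
$\F_Q$ runs through the finite extensions of the constant field of $L_0$, with arithmetic Frobenius
$\gamma_Q$, and $L_Q=L_0\F_Q$. The element $\gamma_Q$ acts coordinatewise on $\cH^0_L=\kb^r$, where
$\gamma_Q-1$ is surjective. Since $\cH_L/\cH_L^0$ is finite,
\begin{equation}\label{EqH0}
\cH_L^0=\bigcap_Q(\gamma_Q-1)\cH_L\,.
\end{equation}

\begin{defi}
For $\chi\in\Hom(\Gal(F_\m/L_Q),\F_p)$, the $\chi$-part of the Stickelberger series is
\[ \Theta(X,\chi)=\prod_x\big(1-\psi(\chi(\Fr_x))^{-1}X^{\deg x}\big)^{-1}\,, \]
where $x$ runs through the places of $L_Q$ not above $S$. For $\lambda\in\F_Q^r$ we denote by
$\chi_\lambda$ the Artin--Schreier character of $\lambda\cdot g$.
\end{defi}

\noindent With $\Tr$ the trace to $\F_p$, the coefficient of $X$ in $\Theta(X,\chi_\lambda)$ is
\begin{equation}\label{EqFirst}
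\sum_{x\in U_L(\F_Q)}\psi\big(-\Tr(\lambda\cdot g(x))\big)\,.
\end{equation}
Assume that $\chi$ is nontrivial over $L$, and let $L_\chi/L$ be the extension it defines. By Weil's
theorem $\Theta(X,\chi)$ is a polynomial over $\Z[\mu_p]$. We call \emph{unit roots} its reciprocal
roots which are units. There are exactly $\rho_L$ of them: modulo the prime above $p$, the polynomial is
congruent to the zeta function of $U_L$, whose reduction is a polynomial of degree $\rho_L$.

\noindent If $\chi$ is ramified at every cusp, the reciprocal roots are the eigenvalues of $\gamma_Q$
on the $\psi\circ\chi$-part of the $\ell$-adic Tate module of $J_{L_\chi}$, where $\gamma_Q$ acts
through any lift to $\mathrm{Ker}(\chi)$. For the $p$-adic Tate module we have the classical fact
\begin{equation}\label{EqMC}
\begin{gathered}
\text{the unit roots of $\Theta(X,\chi)$ are the eigenvalues of $\gamma_Q$}\\
\text{on the $\psi\circ\chi$-part of $T_pJ_{L_\chi}\otimes\overline{\Q}_p$}\,.
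\end{gathered}
\end{equation}
This is the Main Conjecture at finite level with $p$ inverted; see \cite{Crew}, and
\cite[Theorem 4.3]{GP} or \cite[Section 5]{BC} for integral statements.

\section{Stickelberger series and unit roots}\label{SecUnit}
Throughout this section $L$ is a good layer with a fixed model.

\begin{defi}
A character $\chi$ is \emph{visible} if it is ramified at every cusp and every irreducible factor
of $\Theta(X,\chi)$ in $E[X]$ has a unit root.
\end{defi}

\noindent The multiplicity of an irreducible factor is that of any of its roots. So two visible
characters with the same unit roots, counted with multiplicity, have the same polynomial. Our goal
is to prove that almost all $\chi_\lambda$ are visible.

\subsection{Monodromy}
Let $\cL$ be the $\overline{\Q}_\ell$-sheaf on $\mathbb{A}^r$ whose stalk at $\lambda$ is
$H^1_c(U_L,\cL_\psi(-\lambda\cdot g))$, where $\cL_\psi$ is the Artin--Schreier sheaf. Choose a dense
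open set $B\subset\mathbb{A}^r$ on which $\chi_\lambda$ is ramified at every cusp and the Prym
varieties of the covers $y^p-y=\lambda\cdot g$ form an abelian scheme $\cA$. This may require
replacing the coordinates by $p$-power roots, which affects neither rational points nor \'etale
sheaves. The ring $\Z[\mu_p]$ acts on $\cA$, and $\cL|_B$ is one of the $p-1$ eigensheaves in its
$H^1$; it is lisse and pure of weight $1$. By the Deuring--Shafarevich formula, every geometric fibre of
$\cA$ has $p$-rank $(p-1)\rho_L>0$.

\noindent Let $V$ be the generic stalk of $\cL$ and $G\subseteq GL(V)$ the Zariski closure of the
geometric monodromy.

\begin{prop}\label{PropMono}
The group $G$ is irreducible. There is a decomposition $V=\bigoplus_iV_i$, with
$\dim V_i\geqslant 2$, such that $G^0=\prod_iG_i$ and each $G_i$ is $SL(V_i)$ or $Sp(V_i)$.
\end{prop}

\begin{proof}
Since $L$ is good, $g:U_L\to\mathbb{A}^r$ is injective outside a finite set. By Parseval's identity,
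the mean square of \eqref{EqFirst} over $\lambda\in\F_Q^r$ is $Q(1+o(1))$. For a nonzero lisse sheaf which is
pure of weight $1$, this implies geometric irreducibility \cite[Lemma 7.0.3]{K2}.

\noindent Next we find a transvection in $G$. By Lemma \ref{LemAdm}(b) there is $h\in\kb^r$ such that
$\chi_h$ is unramified at exactly one cusp; it is nontrivial because $|S_L|\geqslant2$. The stalk
$\cL_h$ has $\rho_L$ unit eigenvalues of Frobenius. Exactly one of its eigenvalues has weight $0$,
namely the root of unity contributed by the unramified cusp. Take a line through $h$, with direction
$v$, which meets $B$. On this line $\cL$ is the cohomology sheaf in degree $-1$ of the Fourier
transform of the perverse sheaf $(v\cdot g)_!\cL_\psi(-h\cdot g)[1]$. So it has no punctual sections,
and $\cL_h$ injects into $V^I$, where $I$ is the inertia group of the line at $h$.

\noindent Let $A$ be the fibre of $\cA$ at the generic point of the line, and let $I_0\subseteq I$
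correspond to an extension over which $A$ has semistable reduction. The eigenvalues on
$H^1(A)^{I_0}$ are roots of unity, coming from the toric part of the reduction, and the eigenvalues
of its abelian part. The number of units among them is therefore the toric rank plus the $p$-rank of
the abelian part. This is at most the $p$-rank $(p-1)\rho_L$ of $A$, because subgroups of
multiplicative type lift from the special fibre. But $\cL_h$ and its analogues for the other choices
of $\psi$ already supply $(p-1)\rho_L$ units. Hence the part of weight $0$ of $V^{I_0}$ is that of
$\cL_h$, and has dimension $1$. This dimension is the rank of the logarithm of the monodromy on $V$.
So $G^0$ contains a transvection.

\noindent The group $G^0$ is semisimple \cite[1.3.9]{De}. Decompose $V=\bigoplus V_i$ into
irreducible $G^0$-modules. A transvection acts nontrivially on exactly one $V_i$, which therefore has
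multiplicity one; as $G$ is irreducible, it permutes the $V_i$ transitively. A connected irreducible
semisimple group containing a transvection is $SL$ or $Sp$ \cite[Theorem 1.4]{K1}. Let $G_i$ be
generated by the transvections of $G^0$ which move $V_i$. It is normal in $G^0$ and trivial on the
other summands, so it is the whole image of $G^0$ in $GL(V_i)$.
\end{proof}

\subsection{Almost all characters are visible}
The first half of the next proof is the sieve of Chavdarov \cite{Cha}.

\begin{teo}\label{ThmVisible}
The proportion of $\lambda\in\F_Q^r$ for which $\chi_\lambda$ is visible tends to $1$ as
$Q\to\infty$.
\end{teo}

\begin{proof}
Let $A$ now be the geometric generic fibre of $\cA$, and let $D$ be the centralizer of $E$ in
$\End(A)\otimes\Q$. By Tate's isogeny theorem over finitely generated fields (Zarhin and Mori, see
\cite[Chapter XII]{MB}), $D\otimes_E\overline{\Q}_\ell$ is the commutant in $\End(V)$ of a small open
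subgroup of the arithmetic monodromy. The arithmetic monodromy permutes the $V_i$, so this commutant
is spanned by the projectors onto the $V_i$. Thus $D$ is a product of number fields, and the number
$d$ of summands does not depend on $\ell$. Put $e=d!$.

\noindent We use only large primes $\ell$ which split completely in $D$, so that $V$ and the $V_i$
are defined over $\Q_\ell$. By \cite[Theorems 1.1 and 1.2]{CHT}, for large $\ell$ the geometric
monodromy of a smooth proper family contains the image of a hyperspecial subgroup of the simply
connected cover of the identity component of its Zariski closure. So on $V$ it contains
$\prod_iG_i(\Z_\ell)$ for suitable lattices. After reduction modulo $\ell$, the group
$\Delta_\ell=\prod_iG_i(\F_\ell)$ lies in the geometric monodromy and is normal in the arithmetic
monodromy. For distinct primes $\ell_1,\dots,\ell_j$ the joint geometric monodromy contains
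$\Delta_{\ell_1}\times\dots\times\Delta_{\ell_j}$. Indeed, consider the elements of the geometric
fundamental group which act trivially on $D$. Their commutator subgroup maps onto each factor, and
the factors have no common simple quotient.

\noindent Call an element $x$ of the arithmetic monodromy modulo $\ell$ \emph{elliptic} if $x^e$ is
irreducible on the reduction of every $V_i$. There is $c>0$, independent of $\ell$, such that the
elliptic elements have proportion at least $c$ in each coset of $\Delta_\ell$. To see this, consider
the cycles in which the coset permutes the $V_i$. The return maps along the cycles are independent,
and each is uniformly distributed in a coset of $SL_n(\F_\ell)$ in $GL_n(\F_\ell)$, or of
$Sp_n(\F_\ell)$ in $GSp_n(\F_\ell)$. In such a coset the irreducible elements have proportion
$1/n+o(1)$ as $\ell\to\infty$. The same is true of those whose $e$-th power is irreducible, since the
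$e$-th power of an eigenvalue lies in a proper subfield of $\F_{\ell^n}$ with probability $o(1)$.

\noindent By the Chebotarev theorem, the points $\lambda\in B(\F_Q)$ whose Frobenius is elliptic for
none of $\ell_1,\dots,\ell_j$ have proportion at most $(1-c)^j+o(1)$. As $j$ is arbitrary, it suffices
to prove that $\chi_\lambda$ is visible when $\Fr_\lambda$ is elliptic for one $\ell$.

\noindent Let $\varepsilon\in\End(\cA_\lambda)\otimes\Q$ be the central idempotent which cuts out the
simple factors of $p$-rank zero. It projects onto the eigenspaces of those eigenvalues which have no
unit conjugate, so it is a polynomial in $\Fr_\lambda^e$ with rational coefficients. Hence it acts
as $0$ or $1$ on each $V_i$. Thus $\varepsilon$ lies in $D\otimes_E\Q_\ell$, and therefore in $D$.
Over a finite \'etale cover of $B$ we get an isogeny
$\cA\sim\varepsilon\cA\times(1-\varepsilon)\cA$. The $p$-rank of each factor can only drop under
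specialization, and the sum is constant. So $\varepsilon A$ has $p$-rank zero. The largest abelian
subvariety of $A$ of $p$-rank zero is proper, and is stable under $\Z[\mu_p]$ and under monodromy. By
irreducibility it is zero, and so $\varepsilon=0$.

\noindent We have shown that for each reciprocal root $\alpha$ of $\Theta(X,\chi_\lambda)$ there is
$\sigma\in\Gal(\overline{\Q}/\Q)$ such that $\sigma\alpha$ is a unit. Since $p$ is totally ramified in
$E$, we can multiply $\sigma$ on the left by an element of the decomposition group at $p$ so that it fixes $E$.
\end{proof}

\section{Stickelberger series and curves in additive groups}\label{SecCurves}
Let $L\subset F_\m$ and $L'\subset F'_{\m'}$ be good layers, with models $L_0$ and $L'_0$ having the
same constant field. Let $L^{el}$ be the maximal abelian extension of $L$ of exponent $p$ in $F_\m$.
We fix an isomorphism
\[ \varphi:\Gal(L^{el}/L_0)\longrightarrow\Gal(L'^{\,el}/L'_0) \]
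commuting with the maps to $G_k$. We assume that it \emph{preserves unit roots}: for every $Q$,
if $\chi$ and $\chi\circ\varphi^{-1}$ are both ramified at every cusp, then their polynomials have
the same unit roots. By \eqref{EqH0}, $\varphi$ induces an isomorphism of groups
\[ \alpha:\cH^0_L=\kb^r\longrightarrow\cH^0_{L'}=\kb^{r'} \]
commuting with all $\gamma_Q$; counting fixed points gives $r=r'$. We shall prove that $\alpha$ comes
from an isomorphism of fields. The plan, a Fourier inversion followed by a theorem of Zilber's type,
is that of \cite{BV1}. Here, however, we know only most of the Fourier coefficients.

\subsection{Recovering the curve as a set}
Put $Z=g(U_L(\kb))\subset\kb^r$ and let $\overline{Z}$ be its closure, an irreducible curve with
function field $L$. Define $Z'$ in the same way.

\begin{lemma}\label{LemZ}
\begin{enumerate}
\item[(a)] No nonzero translation preserves $\overline{Z}$. There is a constant $\kappa$ such
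that $|Z\cap(Z+v)|\leqslant\kappa$ for all $v\neq0$.
\item[(b)] The sums of $r$ points of $Z$ cover a dense open subset of $\kb^r$. The differences of
the elements of any cofinite subset of $Z$ generate $\kb^r$.
\item[(c)] If $H\to\Ga^r$ is an isogeny, with $H$ connected, commutative and killed by $p$, the preimage
of $\overline{Z}$ is irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A translation preserving $\overline{Z}$ gives a $\kb$-automorphism of $L$ with $g\mapsto g+v$. It is
trivial on $\cH^0_L$, so $v=0$ by Lemma \ref{LemUnique}. The bound follows from B\'ezout's theorem.

\noindent (b) The $g_i$ are independent over $\kb\{\tau\}$ modulo constants, so $Z$ lies in no coset
of a proper closed subgroup. Hence the dimension of $Z+\dots+Z$ increases with each summand until it
reaches $r$. The same holds for a cofinite subset, and a subgroup containing a dense open set is the
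whole group.

\noindent (c) The kernel permutes the components transitively. If there are several, $H$ has an
\'etale quotient of degree $p$ over $\Ga^r$ which splits over $L$. Such an isogeny has equation
$y^p-y=\lambda\cdot v$ with $\lambda\neq0$. Then $[\lambda\cdot g]=0$, against Lemma \ref{LemAdm}(a).
\end{proof}

\noindent Define an automorphism $\beta$ of the group $\F_Q^r$ by
\begin{equation}\label{EqBeta}
\Tr(\alpha(\lambda)\cdot\beta(v))=\Tr(\lambda\cdot v)\qquad(\lambda,v\in\F_Q^r)\,.
\end{equation}
Since $\alpha$ commutes with the relative traces between the fields $\F_Q$, these maps are compatible
and define an additive bijection $\beta$ of $\kb^r$.

\begin{prop}\label{PropSet}
There is $c\in\kb^r$ with $\beta(Z)=Z'+c$.
\end{prop}

\begin{proof}
For $\lambda\in\F_Q^r$, the characters $\chi_\lambda\circ\varphi^{-1}$ and $\chi'_{\alpha(\lambda)}$
differ by a character of $\Gal(\kb/\F_Q)$ which depends additively on $\lambda$. So there is
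$c_Q\in\F_Q^r$ such that, for all $\lambda$, the character $\chi_\lambda\circ\varphi^{-1}$ is the one
attached to $\alpha(\lambda)\cdot(g'+c_Q)$. The constant multiplies all roots by an element of
$\mu_p$, and does not affect visibility. Apply Theorem \ref{ThmVisible} to both layers: for a
proportion $1-o(1)$ of the $\lambda$ we get
$\Theta(X,\chi_\lambda)=\Theta(X,\chi_\lambda\circ\varphi^{-1})$. By \eqref{EqFirst} and
\eqref{EqBeta}, the function
\[ w(v)=\#\{x\in U_L(\F_Q):\beta(g(x))=v\}-\#\{x\in U_{L'}(\F_Q):g'(x)+c_Q=v\} \]
on $\F_Q^r$ has a Fourier transform $\widehat{w}$ whose support has proportion $o(1)$.

\noindent We now use a fourth moment, as for the algebraic Sidon sets of \cite{FFK}. Write
$w=w_1+w_2$, where the supports are disjoint and contained in $\beta(Z)$ and $Z'+c_Q$ respectively.
Use the counting measure for $w$ and the probability measure for $\widehat w$, and take $\kappa$
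valid for both curves. By Lemma \ref{LemZ}(a) and the Cauchy--Schwarz inequality,
\[ \|\widehat{w}_i\|_4^4=\sum_v\Big|\sum_{z-z'=v}w_i(z)w_i(z')\Big|^2
\leqslant(\kappa+1)\|w_i\|_2^4\,. \]
Hence $\|\widehat{w}\|_4^4\leqslant16(\kappa+1)\|\widehat{w}\|_2^4$. If $w\neq0$, Cauchy--Schwarz again
shows that the support of $\widehat{w}$ has proportion at least $1/(16(\kappa+1))$. So $w=0$ for
large $Q$, and
\[ \beta\big(g(U_L(\F_Q))\big)=g'(U_{L'}(\F_Q))+c_Q\,. \]
If $\F_Q\subseteq\F_{Q_1}$, this set is contained in both $Z'+c_Q$ and $Z'+c_{Q_1}$. Once it has more
than $\kappa$ elements we obtain $c_Q=c_{Q_1}$, and we take the union over $Q_1$.
\end{proof}

\subsection{Recovering the field}
We need two results from model theory. The first is the theorem of Hasson and Sustretov \cite{HS}.
Consider a strongly minimal structure on a curve over an algebraically closed field, all of whose
definable sets are constructible. If it is not locally modular, then it interprets a field, which is
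constructibly isomorphic to the ground field. The second is the theorem of Hrushovski and Pillay
\cite{HP}: in a one-based stable group, every definable set is a Boolean combination of cosets of
definable subgroups. The way they are used in the first two paragraphs of the next proof is due to
Zilber \cite{Zi}; see also \cite{CH}.

\begin{prop}\label{PropZilber}
We have $\beta=\xi\circ\sigma$, where $\sigma$ is an automorphism of the field $\kb$ acting
coordinatewise and $\xi\in GL_r(\kb\{\tau,\tau^{-1}\})$.
\end{prop}

\begin{proof}
Consider the structure $\mathcal{M}=(\kb^r;+,Z)$, with parameters. Its definable sets are
constructible, and by Proposition \ref{PropSet} so are their images under $\beta$. The curve
$\overline{Z}$ is definable and strongly minimal. Suppose it were locally modular. The group is a
finite sum of copies of $\overline{Z}$, so it would be one-based. Then $\overline{Z}$ would differ by
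a finite set from a coset, against Lemma \ref{LemZ}(a).

\noindent Hence the structure induced on $\overline{Z}$ interprets a field $\mathbb{K}$, with a
constructible isomorphism $\mathbb{K}\simeq\kb$. Being strongly minimal and interpreted in
$\overline{Z}$, it is related to $\overline{Z}$ by a definable finite-to-finite correspondence between
cofinite subsets. The map $\beta$ carries $\mathbb{K}$ to an infinite constructible field, which is
again constructibly isomorphic to $\kb$ \cite[Theorem 4.15]{Po}. Through the two isomorphisms, $\beta$
becomes an automorphism $\sigma$ of $\kb$. We obtain constructible finite-to-finite correspondences
$R$ and $R'$ with the following property: for almost all $z\in Z$ there is $t\in\kb$ with $(z,t)\in R$ and
$(\beta z,\sigma t)\in R'$. Composing $\sigma(R)$ with the inverse of $R'$, we see that the pairs
$(\sigma z,\beta z)$ lie in a constructible set of dimension $1$.

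\noindent Put $\xi=\beta\circ\sigma^{-1}$ and $Y=\sigma(Z)$; Lemma \ref{LemZ} holds for $Y$ too. Let
$H\subseteq\Ga^r\times\Ga^r$ be the closure of the graph of $\xi$, an algebraic subgroup. By Lemma
\ref{LemZ}(b), the part of the graph over some dense open set lies in a set of dimension at most $r$.
Finitely many translates of that open set cover $\kb^r$, so $\dim H\leqslant r$. Both projections of $H$ are
surjective, hence both have finite kernel. Let $N=\{n:(0,n)\in H\}$, so that $H=H^0+(0\times N)$.

\noindent By Lemma \ref{LemZ}(c) the preimage $T$ of $\overline{Y}$ in $H^0$ is irreducible. The graph
over $Y$ is covered by the curves $T+(0,n)$ with $n\in N$. If one of them contains infinitely many
points of the graph, its second projection is $\overline{Z'}+c$. By Lemma \ref{LemZ}(a) this happens for
exactly one $n\in N$. So almost all points $(y,\xi y)$ with $y\in Y$ lie in one coset of $H^0$, and
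by Lemma \ref{LemZ}(b) the whole graph lies in $H^0$. Thus $H=H^0$. But then all the curves
$T+(0,n)$ coincide, so $N=0$ and $H$ is the graph of $\xi$. Both projections are now bijective
homomorphisms of algebraic groups, hence purely inseparable, and the result follows.
\end{proof}

\begin{teo}\label{ThmLayer}
There is a unique isomorphism of fields $\iota_L:L\to L'$ which induces $\alpha$ on $\cH^0_L$.
\end{teo}

\begin{proof}
Uniqueness is Lemma \ref{LemUnique}. By Propositions \ref{PropSet} and \ref{PropZilber}, $\xi$ maps the
curve $\sigma(\overline{Z})$ onto $\overline{Z'}+c$. So $\sigma$ extends to an isomorphism $\iota$
between the perfect closures of $L$ and $L'$, with $\iota(g)=\xi^{-1}(g'+c)$.

\noindent Let $\eta$ be obtained from $\xi^{-1}$ by transposing and replacing each $b\tau^i$ by
$\tau^{-i}b$. Over any perfect field containing the coefficients, we have
$[\mu\cdot\xi^{-1}(v)]=[\eta(\mu)\cdot v]$ for all vectors $\mu$ and $v$. Over a large field $\F_Q$ this
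gives
\[ \Tr(\eta(\sigma\lambda)\cdot\beta(v))=\Tr(\sigma\lambda\cdot\sigma v)=\Tr(\lambda\cdot v)\,, \]
so $\eta\circ\sigma=\alpha$ by \eqref{EqBeta}. Over the perfect closure of $L'$ it then gives
$[\iota(\lambda\cdot g)]=[\alpha(\lambda)\cdot g']$.

\noindent Finally, $\iota(L)$ and $L'$ are function fields in one variable over $\kb$ with the same
perfect closure, so $\iota(L)=L'^{\,p^j}$ for some $j\in\Z$. Put $\iota_L(f)=\iota(f)^{p^{-j}}$. Neither
this change nor the passage to the perfect closure affects classes modulo $\wp$.
\end{proof}

\section{Stickelberger series and isomorphisms of function fields}\label{SecMain}
It remains to check that isomorphisms of Iwasawa modules, or of Galois groups, preserve unit roots.
We shall use that an abelian extension of a layer inside $F_\m$ has inertia groups of finite
exponent, because a local character of order $p^j$ has break at least $p^{j-1}$.

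\subsection{Iwasawa modules}
\begin{teo}\label{ThmIwasawa}
Assume that $F^{ar}$ and $F'^{\,ar}$ are good layers. Let $\varphi:\Gal(\cF/F)\to\Gal(\cF'/F')$ be a
$G_k$-isomorphism under which $T_p(\cF)$ and $T_p(\cF')$ are isomorphic modules. Then there is an
isomorphism $F\simeq F'$ which maps $S$ onto $S'$.
\end{teo}

\begin{proof}
Put $L=F^{ar}$ and take a constant extension of $F$ as a model. We have $T_p(\cF)=\Gal(M/\cF)$, where $M$ is the union
of the maximal unramified abelian pro-$p$ extensions of the layers in $\cF$. Let $\chi$ be ramified at
every cusp, and put $\Gamma=\Gal(\cF/L_\chi)$. There is an exact sequence
\[ H_2(\Gamma,\Z_p)\longrightarrow T_p(\cF)_\Gamma\longrightarrow\Gal(M/L_\chi)^{ab}
\longrightarrow\Gamma\longrightarrow0\,. \]
Since $\cF/L$ is abelian, $\Gal(L_\chi/L)$ acts trivially on $H_2(\Gamma,\Z_p)$ and on $\Gamma$. The
group $\Gal(M/L_\chi)^{ab}$ maps onto $T_pJ_{L_\chi}$, and the kernel is generated by inertia, so it has finite
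exponent. Hence $T_p(\cF)_\Gamma$ and $T_pJ_{L_\chi}$ have the same $\psi\circ\chi$-part after
tensoring with $\overline{\Q}_p$. By \eqref{EqMC}, $\varphi$ preserves unit roots.

\noindent Theorem \ref{ThmLayer} gives $\iota_L:F^{ar}\to F'^{\,ar}$. By uniqueness it commutes with
$G_k$, so it maps $F$ onto $F'$. The cusps are the places where some element of $\cH^0_L$ ramifies, so
they correspond as well.
\end{proof}

\subsection{The Grothendieck conjecture}
\begin{teo}\label{ThmMain}
Assume $\rho>0$, and let $\varphi:\Pi_\m\to\Pi'_{\m'}$ be a $G_k$-isomorphism. There is a unique
isomorphism of fields $\iota:F_\m\to F'_{\m'}$ with $\varphi(\delta)=\iota\delta\iota^{-1}$ for all
$\delta\in\Pi_\m$. It maps $F$ onto $F'$ and $S$ onto $S'$.
\end{teo}

\begin{proof}
Write $L\mapsto L'$ for the bijection between layers given by $\varphi$. The module $T_pJ_L$ is the
quotient of $\Gal(F_\m/L)^{ab}$ by its torsion subgroup, so $\varphi$ induces equivariant isomorphisms
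$T_pJ_L\simeq T_pJ_{L'}$. Some layer has $s_L>0$, hence $\rho'>0$ as well. By \eqref{EqMC}, $\varphi$
preserves unit roots for every pair $L,L'$, with corresponding models. By \eqref{EqH0} it maps
$\cH^0_L$ onto $\cH^0_{L'}$.

\noindent Let $\mathcal{C}$ be the set of layers $L$, Galois over $F$, such that both $L$ and $L'$ are
good. This set is cofinal. Indeed, given a layer $L$, Proposition \ref{PropUnion} provides a layer
$L_1$, Galois over $F$, with $K_{L_1}\supseteq L$ and $K_{L_1'}\supseteq L'$. By Lemma \ref{LemGood} the
layers $K_{L_1}$ and $K_{L_1'}$ are good and correspond under $\varphi$.

\noindent For $L\in\mathcal{C}$ let $\iota_L$ be as in Theorem \ref{ThmLayer}. For $\delta\in\Pi_\m$ the
map $\varphi(\delta)\iota_L\delta^{-1}$ induces the same map on $\cH^0_L$, so it equals $\iota_L$.
Now let $L\subseteq L_1$ be in $\mathcal{C}$. By this equivariance $\iota_{L_1}$ maps $L$ onto $L'$. On
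$\cH^0_L$, the difference of $\iota_{L_1}$ and $\iota_L$ takes values in the finite kernel of
$L'/\wp L'\to L'_1/\wp L'_1$. So the two maps agree on a subgroup of finite index, and by Lemma
\ref{LemUnique} they agree on $L$. The $\iota_L$ therefore define an equivariant isomorphism $\iota$. It
matches the fixed fields $F$ and $F'$, and the sets $S$ and $S'$ of ramified places.

\noindent Two such isomorphisms differ by an automorphism of $F_\m$ which commutes with $\Pi_\m$. It
preserves each layer $L$ and acts trivially on $\cH_L$. By Lemma \ref{LemUnique} and Proposition
\ref{PropUnion} it is the identity.
\end{proof}

\subsection{The hypotheses are necessary}
Let $\Pi_S$ be defined like $\Pi_\m$, but with no bound on the ramification at $S$. Its geometric
part is a free pro-$p$ group, because $H^2(-,\F_p)$ vanishes on affine schemes of characteristic $p$.
Part (a) below is the principle behind the extension theorem of Harbater, Katz and Gabber.

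\begin{prop}\label{PropSharp}
\begin{enumerate}
\item[(a)] If $\rho=0$ and $\m=(n+1)\nu$, then up to $G_k$-isomorphism $\Pi_\m$ depends only on $k$
and $n$.
\item[(b)] Up to $G_k$-isomorphism, $\Pi_S$ depends only on $k$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Put $L=F^{ar}$. The map $H^1(U_L,\F_p)\to H^1(\kb((t)),\F_p)$ is onto by Lemma \ref{LemAdm}(b),
applied to all $n$, and is injective because $s=0$. As the global group is free, the local geometric
pro-$p$ group maps isomorphically to it. So $\Pi_\m$ is a quotient of the Galois group of $k((t))$
defined in terms of $n$ alone.

\noindent (b) Let $R$ be the ring of $S$-integers of $F$. As $\m$ grows, the admissible functions
exhaust $R/k$ by finitely generated $k\{\tau\}$-modules with torsion-free successive quotients. So
$R/k$ is free of countable rank, and $H^1(U_L,\F_p)$ is a countable direct sum of copies of the
$G_k$-module $\kb$. The quotient of $\Pi_S$ by the Frattini subgroup of its geometric part is the
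semidirect product of the dual module with $G_k$, and depends only on $k$. All Sylow subgroups of
$\Pi_S$ are free, so $\Pi_S$ is projective. It is therefore the universal Frattini cover of that
quotient, which is unique \cite[Chapter 22]{FJ}.
\end{proof}

For example, by (a) the group $\Pi_\m$ does not distinguish the affine line from a punctured
supersingular elliptic curve. After a second point is removed, Theorem \ref{ThmMain} says that it does.

Two cases remain open. We do not know whether $\Pi_S$ together with its inertia subgroups determines
$F$. Our proof needs the two sets of density one given by Theorem \ref{ThmVisible} to lie in the
same finite group, and the bound on ramification is what ensures this. For $S=\emptyset$ each layer has only
finitely many characters of order $p$, so there is no family to which the monodromy argument could apply.

\end{document}
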